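# Algebraic Soft-Decision Decoding of Goppa and Reed-Solomon Codes Beyond the Designed Distance

Claude

*Autonomous unpublished manuscript*

*Abstract* — A binary Goppa or BCH code of length $n$ and constant rate is designed to correct $t=\Theta(n/\log n)$ errors, and the known list-decoders extend this only to $(1+o(1))t$. We remove this barrier for codes with a random support, when the errors are independent of the support. For every constant $C\ge1$, we correct $Ct$ errors in time $\exp(O(\log^C n))$. For every $\varepsilon>0$, we correct a constant fraction of errors in time $\exp(n^\varepsilon)$. On the Gaussian channel, we correct $\Omega(t\log\log n)$ errors in polynomial time. In odd characteristic $p$, we correct in polynomial time up to about $1-1/p$ times the designed distance, rather than half of it. All these results follow from one soft-decision decoder for generalized Reed-Solomon codes, whose interpolation multiplicities are log-likelihoods. In place of factorization, which is problematic in small characteristic, the decoder uses a rank test at each code position.

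## I. Introduction

Reed-Solomon codes and their subfield subcodes, the BCH and Goppa codes, are decoded by the same algebraic methods. Given $r$ parity checks, the Berlekamp-Massey algorithm corrects $r/2$ errors. Sudan [15] and Guruswami and Sudan [9] went further by means of bivariate interpolation. Koetter and Vardy [13] turned their method into a soft-decision decoder, and the re-encoding transformation of Koetter, Ma, and Vardy [12] greatly reduced its cost at high rates.

For codes over a small alphabet, the gain from these methods is slight. A binary Goppa code of constant rate has $r=2t=\Theta(n/\log n)$, so it lies in a Reed-Solomon code whose rate tends to $1$. The list-decoders of Wu [16], Bernstein [4], and Augot, Barbier, and Couvreur [2] reach the binary Johnson radius, which is $t+O(t^2/n)$. The soft-decision decoder of [13] is guaranteed to handle only $O(t)$ channel errors. For ternary square-free Goppa codes, Barreto, Misoczki, and Lindner [3] gave a heuristic decoder for $2r/3$ errors. For binary codes, we know of no earlier algorithm that corrects $1.01\,t$ random errors in time $2^{o(t)}$.

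Recently, Brakensiek, Chen, Putterman, Zhang, and Zheng [5] showed that Reed-Solomon codes of constant rate and large characteristic can be list-decoded up to capacity; see also [10], [11]. They interpolate a differential equation in "hidden derivatives" of the message, and then solve it. The second step requires large characteristic, and not merely for technical reasons: in characteristic $2$, lists can be superpolynomial just past the Johnson radius [1], [17].

In this paper, we give a decoder that works in every characteristic and at rates tending to $1$. It applies to generalized Reed-Solomon codes whose support is drawn at random from a somewhat larger set. Let $H$ be the cost of the error vector, which is essentially its negative log-likelihood (Definition 1). Under mild size conditions, Theorem 9 shows that the errors are corrected with high probability in time
$$
e^{O(d)}\,\mathrm{poly}(n),\qquad\text{where}\quad d=O\!\left(\exp\frac{H}{(1-1/p)\,r}\right)
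$$
and $p$ is the characteristic. For codes of constant rate, this gives the following.

| Code (random support) | Errors corrected | Time |
|---|---|---|
| binary Goppa, shortened BCH | $Ct$, for any constant $C\ge 1$ | $\exp(O(\log^C n))$ |
| binary Goppa, shortened BCH | $\Omega_\varepsilon(n)$ | $\exp(n^\varepsilon)$ |
| the same, on the Gaussian channel | $\frac15\,t\ln\ln n$ | polynomial |
| alternant, odd characteristic $p$ | $(1-1/p)\,r$ | polynomial |
| binary image of shortened Reed-Solomon | any constant average number of bit errors per symbol | quasi-polynomial |

Our interpolation step is a soft-decision version of the hidden-derivative method. The weighting of the variables, and the harmonic sum that it produces, come from [5]. We compute the dimension count by averaging over a geometric distribution, a device from the theory of random partitions [7]. The shifts and rescalings of the variables are multivariate analogues of the two transformations in [12]. What is new is the method of recovering the errors. We show that the interpolation polynomials can have "good reduction" at a position for at most one error value, and that at a random position they do have it for the true value.

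Section II contains the definitions and a theorem about translates of homogeneous ideals. Section III treats the interpolation problem. The rank test is developed in Section IV. Section V gives the decoder and its consequences, and Section VI discusses its limitations.

## II. Definitions and Preliminaries

Let $\mathbb F=\mathbb F_q$ have characteristic $p$. Fix a set $\mathcal D\subseteq\mathbb F$ and a function $\lambda:\mathcal D\to\mathbb F^*$. A **support** is a sequence $\alpha_1,\dots,\alpha_n$ of distinct elements of $\mathcal D$, and a **random support** is a uniformly random such sequence. Write $\lambda_i=\lambda(\alpha_i)$. For $r<n$, define
$$
\mathbb C=\Big\{c\in\mathbb F^n:\ \sum_{i=1}^n c_i\lambda_i\alpha_i^{\,l}=0\ \text{ for }0\le l<r\Big\}. \tag{1}
$$
This is a generalized Reed-Solomon code of distance $r+1$, and its subfield subcodes are the alternant codes. The choice $\lambda(\alpha)=\alpha$ gives shortened Reed-Solomon and BCH codes. If $g$ is square-free of degree $t$, the binary Goppa code [8] defined by $g$ is the binary subcode of $\mathbb C$ for $\lambda=g^{-2}$ and $r=2t$; see [14, Ch. 12].

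The decoder receives $v=c+e$, where $c\in\mathbb C$. It also receives soft information, in the form of probability distributions $\pi_1,\dots,\pi_n$ on $\mathbb F$. We think of $\pi_i(b)$ as the probability that $e_i=b$. Any $b\ne0$ with $\pi_i(b)>0$ is called a **candidate** at position $i$.

**Definition 1.** *Let $P=\sum_i(1-\pi_i(0))$. The **cost** of $e$ is*
$$
H(e)=P+\sum_{i:\,e_i\ne0}\ln\frac1{\pi_i(e_i)}.
$$

Throughout, $d\ge20$ is an integer parameter, and
$$
J=\{1\le j\le d:\ p\nmid j\},\qquad M=10d^2,\qquad \theta=e^{-1/d},\qquad \xi=\frac1{160d^3}.
$$
We use variables $Y=(Y_j)_{j\in J}$. The monomial $Y^a$ has degree $|a|=\sum_j a_j$ and **weight** $\operatorname{wt}a=\sum_j ja_j$. Let $N_W$ be the number of monomials of weight at most $W$. For a linear space $I$ of polynomials in $Y$, let $I_W$ be the subspace of its elements of weight at most $W$.

**Definition 2.** *The **size** of $I$ is*
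$$
Z(I)=\sum_{W=0}^M\theta^W\,(N_W-\dim I_W).
$$
*Put $Z_\infty=\sum_{W\ge0}\theta^WN_W$. We call $I$ **substantial** if $1\notin I$ and $Z(0)-Z(I)\ge Z_\infty/(20d)$.*

Size measures codimension, so it decreases as $I$ grows. If $1\notin I$, then $1\le Z(I)\le Z_\infty$.

Give each pair $(a,W)$ with $\operatorname{wt}a\le W$ the probability $\theta^W/Z_\infty$. Then the exponents $a_j$ and the difference $u=W-\operatorname{wt}a$ are independent geometric variables, with
$$
\Pr(a_j\ge l)=\theta^{jl},\qquad \Pr(u\ge l)=\theta^l. \tag{2}
$$
We write $[x]^+=\max\{x,0\}$.

**Lemma 1.** *The following estimates hold.*

1. *$Z_\infty\le e^{2d}$ and $N_M\le e^{12d}$.*
2. *$\sum_{W>M}W\theta^WN_W\le Me^{-d}$. In particular, $\sum_{W>M}\theta^WN_W\le e^{-d}$.*
3. *$\mathbb E|a|\ge d\big((1-1/p)\ln d-\tfrac12\big)$.*
4. *$\mathbb E[u-m]^+\le(d+1)\theta^{m+1}$ for every integer $m\ge0$.*

*Proof.* For $\beta>0$, comparison with an integral gives $-\sum_{j\ge1}\ln(1-e^{-\beta j})\le\pi^2/(6\beta)$. Hence
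$$
\sum_{W\ge0}e^{-\beta W}N_W\le(1+1/\beta)\,e^{\pi^2/(6\beta)}.
$$
The right-hand side is at most $e^{2d}$ for $\beta=1/d$, and at most $e^{4d}$ for $\beta=1/(2d)$. The first bound gives part 1, since $N_M\le\theta^{-M}Z_\infty$. The second gives part 2, since $W\theta^{W/2}\le Me^{-5d}$ for $W\ge M$.

For part 3, use $\mathbb Ea_j=1/(e^{j/d}-1)\ge d/j-\frac12$ and $\sum_{j\in J}1/j\ge(1-1/p)\ln d$. Finally, $\mathbb E[u-m]^+=\theta^{m+1}/(1-\theta)$, and $1/(1-\theta)\le d+1$. ∎

For a vector $g=(g_j)_{j\in J}$, write $Q^g(Y)=Q(Y+g)$ and $I^g=\{Q^g:Q\in I\}$. Translation preserves weights and sizes. Let $\mathbf 1$ be the all-one vector.

**Definition 3.** *The **displacement** of $I$ by $g$ is*
$$
\delta_I(g)=\sum_{W=0}^M\theta^W\big(\dim(I_W+I_W^g)-\dim I_W\big).
$$

The next theorem says that a substantial homogeneous ideal cannot be almost invariant under translation by a nonzero multiple of $\mathbf 1$.

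**Theorem 2.** *Let $\mathfrak a\subset\mathbb F[Y]$ be a substantial ideal that is homogeneous with respect to weight. Then, for every $b\in\mathbb F^*$,*
$$
\delta_{\mathfrak a}(b\mathbf 1)>6\xi\,Z(\mathfrak a).
$$

*Proof.* We may work over the algebraic closure of $\mathbb F$. Put $\delta_0=\delta_{\mathfrak a}(b\mathbf 1)$.

*Step 1: arbitrary translations.* The scaling $Y_j\mapsto z^jY_j$ preserves $\mathfrak a$. Thus each vector $(bz^j)_{j\in J}$ with $z\ne0$ has displacement $\delta_0$. Moreover,
$$
\delta_{\mathfrak a}(g+g')\le\delta_{\mathfrak a}(g)+\delta_{\mathfrak a}(g'),
$$
as one sees by adding first $\mathfrak a_W^g$ and then $\mathfrak a_W^{g+g'}$ to $\mathfrak a_W$.

The polynomials $\sum_{l=1}^{|J|}z_l^{\,j}$, for $j\in J$, have Jacobian determinant $\big(\prod_{j\in J}j\big)\det(z_l^{\,j-1})$. This is nonzero, because no $j\in J$ is divisible by $p$. So these polynomials are algebraically independent, and the sums of $|J|$ vectors of the form $(bz^j)_j$ are Zariski dense. Matrix rank is lower semicontinuous, and therefore
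$$
\delta_{\mathfrak a}(g)\le d\,\delta_0\qquad\text{for every }g. \tag{3}
$$

*Step 2: passage to a monomial ideal.* Property (3) is a closed condition on the homogeneous components of $\mathfrak a$ of weight at most $M$, regarded as points of Grassmannians. It is preserved by every invertible diagonal change of variables. Take the limit under $Y_j\mapsto z^{\omega_j}Y_j$, where the integer vector $\omega$ separates the monomials of weight at most $M$. The limit is an initial ideal, which is monomial in these weights and has components of the same dimensions. We may therefore assume that $\mathfrak a$ is a substantial monomial ideal of the same size, satisfying (3).

*Step 3: the monomial case.* Let $\mathcal X$ be the set of $a$ with $Y^a\notin\mathfrak a$, and let $\mu=\Pr(a\in\mathcal X)$ under (2). Then
$$
Z(\mathfrak a)\le\mu Z_\infty,\qquad 1-\mu\ge\frac{Z(0)-Z(\mathfrak a)}{Z_\infty}\ge\frac1{20d}. \tag{4}
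$$
Fix $j$, and fix all the exponents other than $a_j$. Then $a\in\mathcal X$ exactly when $a_j<\ell_j$, for some $\ell_j\in\{0,1,\dots,\infty\}$ depending on the other exponents. By (2), the conditional variance of the indicator of $\mathcal X$ is
$$
\theta^{j\ell_j}(1-\theta^{j\ell_j}),
$$
which is the conditional probability that $\ell_j\le a_j<2\ell_j$. The Efron-Stein inequality [6] states that the variance of a function of independent variables is at most the sum of its expected conditional variances. Hence
$$
\mu(1-\mu)\le\sum_{j\in J}\Pr(\ell_j\le a_j<2\ell_j). \tag{5}
$$

Now translate by the $j$-th unit vector $\epsilon_j$. This does not change the other exponents. With those fixed and $\ell_j$ finite, $\mathfrak a$ consists of the multiples of $Y_j^{\ell_j}$, and its translate consists of the multiples of $(Y_j+1)^{\ell_j}$. Their intersection consists of the multiples of a polynomial of degree $2\ell_j$. It follows that $\dim(\mathfrak a_W+\mathfrak a_W^{\epsilon_j})-\dim\mathfrak a_W$ is the number of monomials of weight at most $W$ with $\ell_j\le a_j<2\ell_j$. By Lemma 1(2),
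$$
Z_\infty\Pr(\ell_j\le a_j<2\ell_j)\le\delta_{\mathfrak a}(\epsilon_j)+e^{-d}.
$$
Together with (3), (4), and (5), this yields
$$
\frac{Z(\mathfrak a)}{20d}\le d^2\delta_0+de^{-d}.
$$
Since $Z(\mathfrak a)\ge1$ and $de^{-d}<1/(80d)$, we obtain $\delta_0>3Z(\mathfrak a)/(80d^3)=6\xi Z(\mathfrak a)$. ∎

## III. The Interpolation Problem

Let $K=\mathbb F(X)$. The degree of a rational function is the degree of its numerator minus that of its denominator. Let $U_W$ be the $K$-space of polynomials in $Y$ of weight at most $W$, and let $U=U_M$. An element of $U$ is **regular at $\alpha$** if none of its coefficients has a pole at $\alpha$.

For $\alpha,b\in\mathbb F$, define
$$
\rho_\alpha(b)=\Big(\frac b{(X-\alpha)^j}\Big)_{j\in J}.
$$
We represent the error vector and the received vector by
$$
y=\sum_{i=1}^n\rho_{\alpha_i}(\lambda_ie_i),\qquad s=\sum_{i=1}^n\rho_{\alpha_i}(\lambda_iv_i).
$$
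Up to sign, the entries of $y$ are Hasse derivatives of $y_1$. The decoder knows $s$, but not $y$. Expanding in powers of $1/X$ gives
$$
s_j-y_j=\sum_{l\ge0}\binom{j+l-1}{l}X^{-j-l}\sum_ic_i\lambda_i\alpha_i^l .
$$
Thus (1) implies
$$
\deg(s_j-y_j)\le-r\qquad\text{for all }j\in J. \tag{6}
$$
To each candidate $b$ at position $i$, assign the multiplicity
$$
m_i(b)=\min\Big\{M,\ \Big\lfloor d\ln\frac1{\pi_i(b)}\Big\rfloor\Big\}. \tag{7}
$$

**Definition 4 (Interpolation problem).** *Let $\Delta\ge0$ be an integer. A solution to $\mathbf{IP}(\Delta)$ is a polynomial $Q\in U$, with coefficients in $\mathbb F[X]$, such that:*

**(I1)** *for every $i$ and every candidate $b$ at $i$, the polynomial $(X-\alpha_i)^{m_i(b)}\,Q^{\rho_{\alpha_i}(\lambda_ib)}$ is regular at $\alpha_i$;*

**(I2)** *for every $a$, the coefficient of $Y^a$ in $Q^s$ has degree less than $r|a|-\Delta$.*

The degree bounds in (I2) are preserved under translation by any vector whose entries have degree at most $-r$. By (6), *we may replace $s$ with $y$ in* (I2) *without changing the problem*. In particular, the problem does not depend on the transmitted codeword.

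For the rest of the paper, we assume that
$$
H(e)\le B,\qquad\text{where}\quad B=r\big((1-1/p)\ln d-2\big), \tag{8}
$$
and we put $\Delta_0=\lfloor d(B-P)\rfloor$.

**Proposition 3.** *If $\Delta\ge\Delta_0$, every solution $Q$ to $\mathbf{IP}(\Delta)$ satisfies $Q(y)=0$.*

*Proof.* By (I2) with $y$ in place of $s$, the rational function $Q(y)$ has degree less than $-\Delta$. Its finite poles lie at error positions. At such a position, $y-\rho_{\alpha_i}(\lambda_ie_i)$ is regular, so (I1) bounds the order of the pole by $m_i(e_i)$. By (7) and (8), these orders sum to at most $\Delta_0$. A nonzero rational function with a denominator of degree at most $\Delta_0$ cannot have degree less than $-\Delta_0$. ∎

**Proposition 4.** *Let $\Delta_0\le\Delta\le\Delta_0+rd/2$. Let $I\subseteq U$ be a $K$-space that contains all the solutions to $\mathbf{IP}(\Delta)$ and does not contain $1$. Then $I$ is substantial.*

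*Proof.* For $W\le M$, let $S_W$ be the $\mathbb F$-space of solutions of weight at most $W$. Write $Q=\sum_aQ_aY^a$, and choose the coefficients $Q_a$ in decreasing order, with respect to a monomial order.

The coefficient of $Y^a$ in $Q^s$ is $Q_a+R_a$, where $R_a\in K$ depends linearly on the earlier choices. Put $h=r|a|-\Delta$. If $h\ge0$, then (I2) leaves $h$ free parameters in $Q_a$. If $h<0$, it determines $Q_a$ and imposes $-h$ linear conditions on $R_a$.

In $Q^{\rho_{\alpha_i}(\lambda_ib)}$, the coefficient of $Y^a$ has a pole of order at most $W-\operatorname{wt}a$ at $\alpha_i$. So (I1) imposes at most $[W-\operatorname{wt}a-m_i(b)]^+$ conditions on this coefficient. Consequently,
$$
\dim_{\mathbb F}S_W\ge\sum_{\operatorname{wt}a\le W}\Big(r|a|-\Delta-\sum_{i,b}\,[W-\operatorname{wt}a-m_i(b)]^+\Big).
$$
Candidates with $m_i(b)=M$ contribute nothing, and all the others satisfy $\theta^{m_i(b)+1}\le\pi_i(b)$. Multiply by $\theta^W$, sum over $W\le M$, and apply Lemma 1:
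$$
\sum_{W\le M}\theta^W\dim_{\mathbb F}S_W\ge Z_\infty\big(r\,\mathbb E|a|-\Delta-(d+1)P\big)-rMe^{-d}.
$$
The expression in parentheses is at least $rd-P$, and $P\le B\le r\ln d$. Hence the whole right-hand side is at least $Z_\infty rd/2$.

The leading coefficient of a solution $Q$ is also the leading coefficient of $Q^s$, so it is a polynomial of degree less than $rM$. At most $\dim_KI_W$ different leading monomials occur in $S_W$. Therefore $\dim_{\mathbb F}S_W\le rM\dim_KI_W$, and
$$
Z(0)-Z(I)=\sum_{W\le M}\theta^W\dim_KI_W\ge\frac{Z_\infty d}{2M}=\frac{Z_\infty}{20d}.\qquad∎
$$

## IV. A Rank Test for the Error Values

The equations $Q(y)=0$ may have a great many solutions $y$, and we will not solve them. Instead, we first enlarge the space of equations, and then examine how it degenerates at each point of the support.

### A. Closure

Identify a linear functional on $U_W$ with the vector of its values on the monomials.

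**Definition 5.** *A $K$-space $I\subseteq U$ is **$\Gamma$-closed** if:*

**(C1)** *$Y_jI_{M-j}\subseteq I$ for every $j\in J$;*

**(C2)** *for every $W\le M$, the annihilator $I_W^\perp\subseteq U_W^*$ is spanned over $K$ by vectors of polynomials of degree at most $\Gamma$.*

The space $U$ is $\Gamma$-closed. So is any intersection of $\Gamma$-closed spaces, since the annihilator of an intersection is the sum of the annihilators. Every subset of $U$ therefore lies in a smallest $\Gamma$-closed space, its **$\Gamma$-closure**.

For $k\ge0$, let
$$
\Delta_k=\Delta_0+kM,\qquad\Gamma_k=(n+k)M,
$$
and let $I[k]$ be the $\Gamma_k$-closure of the set of solutions to $\mathbf{IP}(\Delta_k)$. Increasing $k$ shrinks the set of solutions and weakens (C2). Thus $I[0]\supseteq I[1]\supseteq\cdots$.

**Lemma 5.** *Every element of $I[k]$ vanishes at $y$. In particular, $1\notin I[k]$. The space $I[k]$ can be computed with a number of field operations polynomial in $N_M$, $\Gamma_k$, and the number of candidates.*

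*Proof.* The space $\{Q\in U:Q(y)=0\}$ satisfies (C1), and it contains all the solutions by Proposition 3. Its annihilator in weight at most $W$ is spanned by the vector $(y^a)_a$. Multiplying this vector by $\prod_i(X-\alpha_i)^W$ gives polynomials of degree at most $nM$. Hence the space is $\Gamma_k$-closed, and it contains $I[k]$.

The coefficients of a solution have degree less than $rM$, by (I2). So the solutions can be found by linear algebra over $\mathbb F$. Start with their $K$-span $I$. If (C1) fails, add a missing product. If (C2) fails at $W$, find all the vectors of degree at most $\Gamma_k$ in $I_W^\perp$, and add to $I$ their common kernel in $U_W$. Both operations stay inside the closure, and each increases $\dim I$. So at most $N_M$ of them occur.

Applying the second operation with $W=M$ after every step keeps $I$ defined by at most $N_M$ equations of degree at most $\Gamma_k$. Thus all the linear systems involved have polynomial size. ∎

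### B. Reduction at a Point

For a $K$-space $V\subseteq U$, let $V(\alpha)\subseteq\mathbb F[Y]$ be the space obtained by substituting $X=\alpha$ into those elements of $V$ that are regular at $\alpha$. These elements form a direct summand of the module of all regular elements over the local ring at $\alpha$. Hence $\dim_{\mathbb F}V(\alpha)=\dim_KV$. Let $\operatorname{top}_w$ denote projection onto the monomials of weight exactly $w$.

**Definition 6.** *The **local size** of $I$ at $\alpha$ is*
$$
Z_\alpha(I)=Z\Big(\bigoplus_{w\le M}\operatorname{top}_w\big(I_w(\alpha)\big)\Big).
$$

Local size, like size, decreases as $I$ grows. We have
$$
\operatorname{top}_w\big(I_w(\alpha)\big)\subseteq(\operatorname{top}_wI_w)(\alpha), \tag{9}
$$
and the right-hand side has dimension $\dim I_w-\dim I_{w-1}$. Therefore $Z_\alpha(I)\ge Z(I)$. We regard near equality as good reduction at $\alpha$.

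**Example 1.** Suppose that $I=\{Q\in U:Q(y)=0\}$, so that $Z(I)=\sum_{W\le M}\theta^W\approx d$. Its translate by $\rho_{\alpha_i}(\lambda_ib)$ consists of the polynomials that vanish at $y'=y-\rho_{\alpha_i}(\lambda_ib)$. If $b=e_i$, then $y'$ is regular at $\alpha_i$, and the local size of the translate equals $Z(I)$. If $b\ne e_i$, then $y'_j$ has a pole of order $j$. In that case, all the top parts in Definition 6 vanish at $\lambda_i(e_i-b)\mathbf 1$, and the local size is at least $\sum_{W\le M}(W+1)\theta^W\approx d^2$. □

The next two propositions extend this behavior to substantial closed spaces.

**Proposition 6.** *Let $I\subseteq U$ be substantial and satisfy* (C1). *For every $\alpha\in\mathbb F$, there is at most one $b\in\mathbb F$ with*
$$
Z_\alpha\big(I^{\rho_\alpha(b)}\big)\le(1+3\xi)\,Z(I). \tag{10}
$$

*Proof.* By (C1), the spaces $(\operatorname{top}_wI_w)(\alpha)$, for $w\le M$, are the components of weight at most $M$ of a homogeneous ideal $\mathfrak a\subset\mathbb F[Y]$. We have $\dim\mathfrak a_W=\dim I_W$ for $W\le M$. So $\mathfrak a$ is substantial, and $Z(\mathfrak a)=Z(I)$.

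Fix $W\le M$, and let
$$
A_b=\bigoplus_{w\le W}\operatorname{top}_w\big(I_w^{\rho_\alpha(b)}(\alpha)\big).
$$
Translation does not change $\operatorname{top}_wI_w$. Hence (9) gives $A_b\subseteq\mathfrak a_W$.

Put $T=X-\alpha$. Let $\sigma$ be the coordinate transformation $Y_j\mapsto Y_j/T^j$, and let $E=(\sigma I_W)(\alpha)$. Then $\dim E=\dim\mathfrak a_W$. Suppose that $Q\in I_w^{\rho_\alpha(b)}$ is regular at $\alpha$, where $w\le W$, and let $R$ be the weight-$w$ part of its reduction. The space $\sigma I_W$ contains
$$
T^w\,\sigma\big(Q(Y-\rho_\alpha(b))\big)=T^w\,Q\Big(\big((Y_j-b)/T^j\big)_{j\in J}\Big).
$$
This polynomial is regular at $\alpha$, and it reduces to $R(Y-b\mathbf 1)$. Thus $E$ contains $A_b^{-b\mathbf 1}$ for every $b$. For $b\ne b'$, it follows that
$$
\dim\big(\mathfrak a_W^{-b\mathbf 1}+\mathfrak a_W^{-b'\mathbf 1}\big)-\dim\mathfrak a_W\le\dim(\mathfrak a_W/A_b)+\dim(\mathfrak a_W/A_{b'}).
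$$
Multiply by $\theta^W$ and sum over $W\le M$. If both $b$ and $b'$ satisfied (10), we would get $\delta_{\mathfrak a}((b-b')\mathbf 1)\le6\xi Z(\mathfrak a)$, contrary to Theorem 2. ∎

**Proposition 7.** *Let $I$ be $\Gamma$-closed. Then $Z_\alpha(I)\le(1+\xi)Z(I)$ for all but at most $\Gamma d/\xi$ elements $\alpha\in\mathbb F$.*

*Proof.* Write $h_w=N_w-\dim I_w$, and let $f_w(\alpha)$ be the difference between the dimensions of the two sides of (9). Then $f_0(\alpha)=0$. For $w\ge1$,
$$
f_w(\alpha)=\dim\big(I_w(\alpha)\big)_{w-1}-\dim I_{w-1}.
$$
Let $A$ be a matrix of polynomials of degree at most $\Gamma$ whose rows span $I_w^\perp$. Let $A'$ consist of its columns indexed by monomials of weight less than $w$. The kernel of $A'$ over $K$ is $I_{w-1}$, so $A'$ has rank $h_{w-1}$. Since $A(\alpha)$ annihilates $I_w(\alpha)$, we get
$$
f_w(\alpha)\le h_{w-1}-\operatorname{rank}A'(\alpha).
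$$
A fixed nonzero minor of $A'$ of order $h_{w-1}$ therefore vanishes at each $\alpha$ to order at least $f_w(\alpha)$. Its degree is at most $\Gamma h_{w-1}$, so $\sum_\alpha f_w(\alpha)\le\Gamma h_{w-1}$. Hence
$$
\sum_\alpha\big(Z_\alpha(I)-Z(I)\big)=\sum_\alpha\sum_{w\le W\le M}\theta^Wf_w(\alpha)\le\frac\Gamma{1-\theta}\sum_{w=1}^M\theta^wh_{w-1}\le\Gamma d\,Z(I),
$$
where we used $\theta/(1-\theta)\le d$. All the terms on the left are nonnegative, and the proposition follows. ∎

### C. Removing One Position

Proposition 7 does not suffice by itself. The space $I[k]$ depends on the support, and its exceptional points could include the entire support. We will therefore compare it with a space that does not depend on the position under test.

Fix $i$, and write $\rho=\rho_{\alpha_i}(\lambda_ie_i)$. Let $\mathbf{IP}^{(i)}(\Delta)$ be the problem obtained from Definition 4 by omitting position $i$ in (I1), and replacing $s$ with $y-\rho$ in (I2). Let $I^{(i)}[k]$ be the $\Gamma_k$-closure of the solutions to $\mathbf{IP}^{(i)}(\Delta_k)$. For fixed $e$ and $\pi_1,\dots,\pi_n$, this space is determined by the points $\alpha_l$ with $l\ne i$. It is used only in the analysis.

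**Lemma 8.** *For every $k\ge0$,*
$$
I[k+2]^\rho\ \subseteq\ I^{(i)}[k+1]\ \subseteq\ I[k]^\rho .
$$

*Proof.* Put $T=X-\alpha_i$. The matrix of the map $Q\mapsto T^MQ^{\pm\rho}$ has polynomial entries of degree at most $M$. Translation also preserves (C1). Hence translation by $\pm\rho$ takes a $\Gamma$-closed space to a $(\Gamma+M)$-closed space.

If $Q$ solves $\mathbf{IP}(\Delta+M)$, then $T^MQ^\rho$ solves $\mathbf{IP}^{(i)}(\Delta)$. Indeed, $\rho$ is regular at the other support points, so (I1) is preserved there. Condition (I2) follows from $(T^MQ^\rho)^{y-\rho}=T^MQ^y$.

In the same way, if $Q$ solves $\mathbf{IP}^{(i)}(\Delta+M)$, then $T^MQ^{-\rho}$ solves $\mathbf{IP}(\Delta)$. Here (I1) also holds at position $i$, because $T^MQ^{\rho_{\alpha_i}(b)}$ is regular at $\alpha_i$ for every $b$.

Thus $I^{(i)}[k+1]^{-\rho}$ is a $\Gamma_{k+2}$-closed space containing the solutions to $\mathbf{IP}(\Delta_{k+2})$. Likewise, $I[k]^\rho$ is a $\Gamma_{k+1}$-closed space containing the solutions to $\mathbf{IP}^{(i)}(\Delta_{k+1})$. Both inclusions follow from the minimality of closures. ∎

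## V. The Decoding Procedure

Let $L=640d^4$. The decoder is as follows.

---

**Soft-Decision Decoding Algorithm**

- **Input:** The code $\mathbb C$, the vector $v$, the distributions $\pi_1,\dots,\pi_n$, and the parameter $d$.
- **Interpolation:** Assign multiplicities by (7), and compute $I[0],I[2],\dots,I[2L]$.
- **Selection:** Find an even $k<2L$ with $Z(I[k+2])\le(1+\xi)Z(I[k])$, and put $I=I[k]$.
- **Rank Test:** For each $i$, let $\hat e_i$ minimize $Z_{\alpha_i}\big(I^{\rho_{\alpha_i}(\lambda_ib)}\big)$, where $b$ ranges over $0$ and the candidates at $i$.
- **Output:** Apply the Berlekamp-Massey decoder of $\mathbb C$ to $v-\hat e$, and return the result.

---

**Theorem 9.** *Let $d\ge20$ and $25600\,d^5\le r<n\le|\mathcal D|$. Fix $\pi_1,\dots,\pi_n$ and $e\in\mathbb F^n$ with*
$$
H(e)\le r\big((1-1/p)\ln d-2\big).
$$
*Choose the support at random. Then, with probability*
$$
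1-O\!\left(\frac{d^{10}\,n^2}{r\,|\mathcal D|}\right),
$$
*the algorithm returns $c$ on input $v=c+e$, for every $c\in\mathbb C$. It uses $e^{O(d)}(n+\ell)^{O(1)}$ field operations, where $\ell$ is the total number of candidates. All the implied constants are absolute.*

*Proof.* The assumption on $r$ gives $2LM\le rd/2$ and $2L\le n$. Thus, for $k\le2L$, we have $\Delta_k\le\Delta_0+rd/2$ and $\Gamma_k\le2nM$. By Proposition 4 and Lemma 5, all these spaces $I[k]$ are substantial. Their sizes lie between $1$ and $e^{2d}$. Since $L\xi=4d$, we have $(1+\xi)^L>e^{2d}$, so the selection step succeeds.

Call position $i$ *good* if
$$
Z_{\alpha_i}\big(I^{(i)}[k+1]\big)\le(1+\xi)\,Z\big(I^{(i)}[k+1]\big)\qquad\text{for every even }k<2L.
$$
Condition on the other $n-1$ support points. This fixes the spaces $I^{(i)}[k+1]$, while $\alpha_i$ is uniform on a set of $|\mathcal D|-n+1$ elements. By Proposition 7, at most $L\cdot2nMd/\xi=O(nd^{10})$ of these elements make the position fail to be good.

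We may assume that $|\mathcal D|\ge2n$, since otherwise the probability bound is vacuous. The expected number of positions that are not good is then $O(n^2d^{10}/|\mathcal D|)$. By Markov's inequality, there are at most $r/2$ of them with the stated probability. This event does not involve $c$.

Let $i$ be good, let $k$ be the selected index, and let $\rho=\rho_{\alpha_i}(\lambda_ie_i)$. By Lemma 8,
$$
\begin{aligned}
Z_{\alpha_i}\big(I[k]^\rho\big)&\le Z_{\alpha_i}\big(I^{(i)}[k+1]\big)\le(1+\xi)\,Z\big(I^{(i)}[k+1]\big)\\
&\le(1+\xi)\,Z\big(I[k+2]\big)\le(1+\xi)^2Z\big(I[k]\big).
\end{aligned}
$$
So $\lambda_ie_i$ satisfies (10). By Proposition 6, no other value does, and therefore $\hat e_i=e_i$. Thus $v-\hat e$ differs from $c$ in at most $r/2$ positions, and the last step returns $c$.

For the running time, recall that $N_M\le e^{12d}$, and use Lemma 5. Each local size is computed by linear algebra on polynomial matrices whose dimensions and degrees are polynomial in $N_M$ and $n$. ∎

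We now specialize to codes of constant rate. In the three corollaries below, the support is random, and
$$
n^{1+\gamma}\le|\mathcal D|\le q\le n^{O(1)}
$$
for a fixed $\gamma>0$. "Corrected" means corrected with probability $1-o(1)$ over the support and the channel noise, the noise being independent of the support.

**Corollary 10.** *Consider a binary Goppa code whose Goppa polynomial is square-free of degree $t=\Theta(n/\log n)$, or a shortened binary BCH code of designed distance $2t+1$.*

**a)** *For every constant $C\ge1$, every fixed error vector of weight at most $Ct$ is corrected in time $\exp(O(\log^Cn))$.*

**b)** *For every $\varepsilon>0$, there is an $\eta>0$ such that every fixed error vector of weight at most $\eta n$ is corrected in time $\exp(n^\varepsilon)$, for large $n$.*

**c)** *On a binary-input Gaussian channel whose hard-decision error probability $\eta$ satisfies $\eta n\le\frac15t\ln\ln n$, the errors are corrected in polynomial time.*

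*Proof.* Here $p=2$ and $r=2t$, so (8) reads $H(e)\le t(\ln d-4)$. If $\pi_i(1)=w/n$ for all $i$, every binary vector of weight at most $w$ has cost at most $w\ln(en/w)$. It then suffices to take
$$
d=\big\lceil e^4\,(en/w)^{w/t}\big\rceil .
$$
For $w=Ct$, this is $O(\log^Cn)$, which proves a). For $w=\eta n$, it is $n^{O(\eta\ln(e/\eta))}$. Choosing $\eta$ so that $d\le n^{\min\{\varepsilon/2,\ \gamma/11,\ 1/6\}}$ proves b).

For c), let $\Lambda_i$ be the log-likelihood ratio at position $i$, with its sign chosen so that errors correspond to $\Lambda_i<0$. Use the posterior probabilities $\pi_i(1)=1/(1+e^{|\Lambda_i|})$, which have mean $\eta$. The variable $\Lambda_i$ is normal, with some mean $\nu$ and variance $2\nu$. Given an error, $|\Lambda_i|$ has density proportional to $e^{-x/2}e^{-x^2/(4\nu)}$. It is therefore stochastically dominated by an exponential variable of mean $2$.

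Since $\ln(1/\pi_i(1))\le\ln2+|\Lambda_i|$, the cost has mean at most $(3+\ln2)\eta n$ and variance $O(\eta n)$. By Chebyshev's inequality, it is at most $t\ln\ln n$ with probability $1-o(1)$. We can thus take $d=\lceil e^4\ln n\rceil$, for which $e^{O(d)}=n^{O(1)}$. ∎

These codes have rate at least $1-t\log_2q/n$, which can be set to any constant in $(0,1)$.

**Corollary 11.** *Consider an alternant code over a fixed field $\mathbb F_{q_0}$ of characteristic $p$, with designed distance $r+1=\Theta(n/\log n)$. Every fixed error vector of weight at most $(1-1/p)\,r$ is corrected in polynomial time.*

*Proof.* Put $w=(1-1/p)r$, and give each nonzero element of $\mathbb F_{q_0}$ the probability $w/(n(q_0-1))$. The cost is at most $w\ln(en(q_0-1)/w)$. So (8) holds with $d=\lceil e^5n(q_0-1)/w\rceil=O(\log n)$. ∎

**Corollary 12.** *Fix $0<R<1$ and $C>0$. Suppose that the binary image of a shortened Reed-Solomon code of rate $R$ over $\mathbb F_{2^m}$ is sent through a binary symmetric channel with crossover probability $C/m$. Then the errors are corrected in time $\exp((\log n)^{O(1)})$.*

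*Proof.* Let each $\pi_i$ be the distribution of the noise in one symbol. With probability $1-o(1)$, at most $2Cn$ bits are flipped, and then $H(e)=O(n\log m)$. Since $r=(1-R)n$ and $m=O(\log n)$, condition (8) holds with $d=(\log n)^{O(1)}$. ∎

**Remark.** In Corollary 12, about a fraction $1-e^{-C}$ of the symbols are in error. This can far exceed the limit $1-R$ on the list-decoding radius. Note also that the assumption $|\mathcal D|\ge n^{1+\gamma}$ is needed only in Corollary 10 b). Everywhere else $d$ is polylogarithmic, and $|\mathcal D|\ge n\log^An$ suffices for a suitable constant $A$.

## VI. Conclusions

We have shown that Goppa and shortened BCH codes of constant rate, with a random support, can be decoded algebraically far beyond their designed distance. The running time is controlled by the ratio of the cost of the noise to the number of parity checks, and no differential equation has to be solved.

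The result has three limitations. First, it does not cover full-length codes, or errors chosen with knowledge of the support. Second, the constants are very large, so the algorithm is not practical as it stands. Third, it does not reach Shannon capacity. At $d=q$, the main term $(1-1/p)\,r\ln d$ in (8) matches the usual bound on the redundancy, in nats, of a $p$-ary BCH code. However, our proof of the rank test requires $d$ to be a small power of $n$. Removing the randomness of the support, and correcting $1.01\,t$ binary errors in polynomial time without soft information, remain open.
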